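\documentclass[11pt]{amsart}

\usepackage[top=1.3in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\overline{\partial}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

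\title[On positive forms on lcK manifolds]{On positive forms on locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textbf{Keywords:} Locally conformally K\"ahler, positive form, product, Monge--Amp\`ere equation.\\
\hspace*{\parindent}\textbf{2020 Mathematics Subject Classification:} 53C55, 32J27, 32W20}


\begin{abstract}
We prove that, at every point of a compact strict locally conformally K\"ahler (lcK) manifold of dimension $n$, all closed positive $(p,p)$-forms with $0<p<n$ degenerate along one and the same weighted flag. For $p\le n-2$ the condition $dd^cS\ge0$ can replace closedness. This single obstruction contains Vaisman's theorem, the non-existence of strict lcK products, and the incompatibility with balanced and pluriclosed metrics. It also shows that freely moving submanifolds have zero intersection numbers, and that no hypersurface in a product of two compact manifolds of dimension at least two is strict lcK.
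\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

A Hermitian metric $\omega$ on a complex manifold $M$ of dimension $n\ge2$ is locally conformally K\"ahler (lcK) if $d\omega=\theta\wedge\omega$ for a closed $1$-form $\theta$, the Lee form. It is strict if $\theta$ is not exact. Hopf manifolds, Vaisman manifolds, Kato surfaces and some Oeljeklaus--Toma manifolds are compact examples; see \cite{ovbook} for an account of the subject. There is no structure theory covering all compact strict lcK manifolds, and a basic problem is to understand what geometry such a manifold can carry.

Three answers are known in full generality. Vaisman \cite{vai80} proved that it carries no K\"ahler metric. Stanciu \cite{sta26} proved that it is not a product. Pan--Sheng--You \cite{psy26} and Gentili--Otiman \cite{go26} proved that it carries no balanced metric. This last result is one part of a conjecture of Ornea and Verbitsky \cite{ov24}, another part of which excludes pluriclosed metrics when $n\ge3$.

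Each of these structures is given by positive forms which satisfy a differential condition and are pointwise non-degenerate. For a product, the forms are the pullbacks of volume forms of the two factors: each one is degenerate, but the pair is not. We show that no such configuration exists, even at a single point.

A real $(p,p)$-form is \emph{positive} if its restriction to every complex $p$-plane is non-negative.

\begin{definition}
\label{def:adm}
Let $(M,\omega,\theta)$ be a compact lcK manifold of dimension $n$. A smooth positive $(p,p)$-form $S$ is \emph{admissible} if either
\begin{enumerate}[(i)]
\item $1\le p\le n-2$ and $dd^cS$ is positive (possibly zero), or
\item $p=n-1$, $dd^cS=0$ and $\deg S:=\int_M d^c\theta\wedge S\le0$.
\end{enumerate}
\end{definition}

In particular, every smooth closed positive $(p,p)$-form with $0<p<n$ is admissible.

\begin{theorem}
\label{thm:main}
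Let $M$ be a compact strict lcK manifold of dimension $n$ and let $x\in M$. There are a basis $e_1,\dots,e_n$ of $T^{1,0}_xM$ and real numbers $\lambda_1,\dots,\lambda_n$ with $\lambda_1+\dots+\lambda_n=0$ which have the following property. If $I\subset\{1,\dots,n\}$ has $p$ elements and $\sum_{j\in I}\lambda_j\le0$, then every admissible $(p,p)$-form vanishes on the plane spanned by the vectors $e_j$, $j\in I$.
\end{theorem}

In other words, there is a family of Hermitian products on $T_xM$, all with the same volume form, along which the norm of every admissible form tends to zero. In the language of invariant theory, the admissible forms are simultaneously unstable under $SL(T^{1,0}_xM)$. We derive the following consequences for a compact strict lcK manifold $M$.
\begin{itemize}
\item Admissible forms whose degrees add up to the top degree have zero exterior product (Corollary \ref{cor:wedge}). The same holds for holomorphic forms of degree less than $n$, closed or not (Corollary \ref{cor:hol}).
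\item If $X,Y$ are compact, of dimension less than $n$, and $\dim X+\dim Y\le n+1$, then no holomorphic map $M\to X\times Y$ has rank $n$ at any point. So $M$ is not a product, a ramified cover of a product, or a hypersurface in a product of manifolds of dimension at least $2$. Nor is it a quotient of a product by a group preserving a volume form on each factor (Corollary \ref{cor:prod}).
\item Two submanifolds of complementary dimensions which move freely in $M$ have intersection number zero (Corollary \ref{cor:free}).
\item No admissible form is strictly positive at any point. This excludes K\"ahler and balanced metrics and, for $n\ge3$, pluriclosed and astheno-K\"ahler ones (Corollary \ref{cor:metrics}).
\end{itemize}

\smallskip

The model for Theorem \ref{thm:main} is the Vaisman case. There, a closed positive form of intermediate degree vanishes on every plane containing the direction of the canonical foliation, by the argument which shows that subvarieties are tangent to this foliation (see \cite{ts99}, \cite{ovbook}). This is our conclusion with weights $(1,\dots,1,1-n)$. The argument uses that $d^c\theta$ is semipositive of rank $n-1$, which fails for general lcK metrics.

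Products were first excluded under additional hypotheses on the factors, in \cite{ts99}, \cite{opv14}, \cite{is19} and \cite{ovv24}. The general proof in \cite{sta26} studies the twisted Bott--Chern classes of the slices $X\times\{y\}$ and reduces the problem to the case of a factor with potential, treated in \cite{ovv24}. It uses the global product structure throughout. The strongest general positivity result we know of is that of \cite{psy26}: $\deg\gamma^{n-1}>0$ for every Gauduchon metric $\gamma$. It is the special case of Theorem \ref{thm:main} in which there is one form, strictly positive and of bidegree $(n-1,n-1)$. Our proof is independent of all these results.

The idea is to treat the K\"ahler cover of $M$ as a punctured neighbourhood of a vertex, which the deck group contracts. By a Monge--Amp\`ere obstacle problem, we take volume from a region around the vertex and spread it evenly over $L$ consecutive shells. The region which is emptied has volume of order $L$, so an admissible $(n-q,n-q)$-form has mass at most of order $L^{q/n}$ on it. We show that no volume escapes through the vertex, and that no mass of such a form enters through it. On an average shell the new metric then has volume of order one, while the form has mass of order $L^{q/n-1}$, which tends to zero.

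Concentrating mass by a Monge--Amp\`ere equation is an idea of Demailly--P\u aun \cite{dp04}, and testing the solution against positive forms comes from Chiose \cite{chi16}. The emptied region is similar to the Hele-Shaw domains of Ross--Witt Nystr\"om \cite{rwn15}.

\medskip

Section \ref{sec:prelim} collects the facts we need on positive forms and plurisubharmonic functions, and sets up an averaging procedure on the K\"ahler cover. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

\textbf{Conventions.} Manifolds are connected and dimensions are complex. We put $d^c=i(\delb-\del)$, so that $dd^c=2i\del\delb$. Forms on $M$ are identified with their pullbacks to a covering space. Positivity is meant in the weak sense used in the introduction. The product of a positive form with a strongly positive form of complementary degree is non-negative \cite[Chapter III]{dem}.

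\bigskip

\textbf{The K\"ahler cover.} From now on $(M,\omega,\theta)$ is a compact strict lcK manifold of dimension $n\ge2$. A conformal change adds an exact form to $\theta$, so it does not affect Definition \ref{def:adm}. By Gauduchon's theorem \cite{gau77} we may therefore assume that
\begin{equation}
\label{eq:gaud}
dd^c\omega^{n-1}=0 .
\end{equation}
Let $\tM\to M$ be the minimal covering on which $\theta$ is exact, and let $\Gamma$ be its deck group. Write $\theta=-d\rho$ on $\tM$. Then $\tilde\omega=e^\rho\omega$ is K\"ahler and
\[
\gamma^*\rho=\rho+\chi(\gamma),\qquad\gamma\in\Gamma,
\]
for a homomorphism $\chi:\Gamma\to\R$. Since the metric is strict, $\chi$ is unbounded. The forms $d\rho$, $d^c\rho$ and $dd^c\rho=d^c\theta$ are defined on $M$. For $t\in\R$ we set
\[
\rho_t=\rho+t,\qquad\omega_t=e^t\tilde\omega=e^{\rho_t}\omega .
\]

\bigskip

\textbf{Positive forms.} Let $e_1,\dots,e_n$ be an $\omega$-orthonormal basis of $T^{1,0}_xM$, so that $\omega=\sum_j i e_j^*\wedge\bar e_j^*$ at $x$. Let $S$ be a real $(p,p)$-form and $|I|=p$. We denote by $S(e_I)$ the coefficient of $\prod_{j\in I}ie_j^*\wedge\bar e_j^*$ in $S$. Thus $S(e_I)=0$ means that $S$ vanishes on the plane spanned by the $e_j$, $j\in I$.

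If $\beta=\sum_j e^{\lambda_j}\,ie_j^*\wedge\bar e_j^*$ with $\sum_j\lambda_j=0$, then $\beta^n=\omega^n$ and
\begin{equation}
\label{eq:trace}
\beta^{n-p}\wedge S=\frac{(n-p)!}{n!}\sum_{|I|=p}e^{-\lambda_I}S(e_I)\;\omega^n,\qquad\text{where }\lambda_I=\sum_{j\in I}\lambda_j .
\end{equation}
The form $\beta^{n-p}$ lies in the interior of the strongly positive cone. Hence, for positive $S$ and any Hermitian product $\beta$,
\begin{equation}
\label{eq:norm}
|S|_\beta\le C_n\,\frac{\beta^{n-p}\wedge S}{\beta^n},
\end{equation}
where $C_n$ depends only on $n$.

\begin{example}
\label{ex:adm}
The following forms are admissible.
\begin{enumerate}[(a)]
\item Smooth closed positive $(p,p)$-forms with $0<p<n$. For $p=n-1$ the degree vanishes, since $d^c\theta=d(d^c\rho)$ is exact on $M$.
\item The forms $f^*h^{m-1}$, where $f$ is a holomorphic map from $M$ to a manifold of dimension $m$ with a Gauduchon metric $h$, and $2\le m\le n-1$.
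\item The forms $i^{p^2}\tau\wedge\bar\tau$, where $\tau$ is a holomorphic $p$-form and $0<p<n$. Indeed, $dd^c(i^{p^2}\tau\wedge\bar\tau)=2i^{(p+1)^2}d\tau\wedge d\bar\tau$ is positive. For $p=n-1$, Stokes' theorem then gives $d\tau=0$, and (a) applies.
\end{enumerate}
\end{example}

\begin{remark}
The signs in Definition \ref{def:adm} cannot be reversed. On the classical Hopf manifold $\omega=dd^c\rho+d\rho\wedge d^c\rho$ with $dd^c\rho\ge0$. This form is strictly positive and satisfies $dd^c\omega=-(dd^c\rho)^2\le0$, while $\omega^{n-1}$ is $dd^c$-closed of positive degree.
\end{remark}

\bigskip

\textbf{Bounded plurisubharmonic functions.} Let $\sigma$ be a K\"ahler form on a complex manifold of dimension $n$. A function $v$ is $\sigma$-psh if its sum with any local potential of $\sigma$ is plurisubharmonic. We write $\alpha_v=\sigma+dd^cv$. We use the following standard results; see \cite{bt82}, \cite{gz17} unless another reference is given.

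\begin{enumerate}[(F1)]
\item For bounded $\sigma$-psh $v$, the powers $\alpha_v^j$ are closed strongly positive currents. They are continuous along bounded monotone sequences, and their masses on compact sets are bounded in terms of $\sup|v|$ and $\sigma$.
\item For bounded $\sigma$-psh $v,w$, we have $\alpha_{\max(v,w)}^n\ge\one_{\{v\ge w\}}\alpha_v^n+\one_{\{v<w\}}\alpha_w^n$.
\item (\cite{bt79}, \cite{ceg84}) Let $B$ be a relatively compact coordinate ball, $\mu\ge0$ a continuous form of top degree on $\overline B$, and $\eps>0$. For any continuous boundary values there is a continuous $\sigma$-psh solution of $\alpha_v^n=e^{\eps v}\mu$ in $B$. By the comparison principle, it lies above every bounded $\sigma$-psh function $w$ with $\alpha_w^n\ge e^{\eps w}\mu$ and $\limsup w\le v$ on $\del B$.
\item (\cite{din09}) Let $\beta$ be a positive definite $(1,1)$-form with constant coefficients in a chart. If $v$ is bounded and $\sigma$-psh and $\alpha_v^n\ge f\beta^n$, with $f\ge0$ bounded and measurable, then $\alpha_v\wedge\beta^{n-1}\ge f^{1/n}\beta^n$.
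\item The non-positive $\sigma$-psh functions which vanish at some point of a fixed compact set form a relatively compact subset of $L^1_{loc}$.
\end{enumerate}

The next lemma is well known; for results related to (c), see \cite{dt21}.

\begin{lemma}
\label{lem:ac}
Let $v$ be a bounded $\sigma$-psh function and let $a$ be the absolutely continuous part of $\alpha_v$, viewed as a semipositive form defined almost everywhere.
\begin{enumerate}[(a)]
\item If $S$ is a smooth positive $(n-q,n-q)$-form, then $\alpha_v^q\wedge S\ge a^q\wedge S$.
\item If $\alpha_v^n\ge f\sigma^n$ with $f\ge0$ locally bounded and measurable, then $a^n\ge f\sigma^n$ almost everywhere.
\item If $v\le0$, then $a=\sigma$ almost everywhere on $\{v=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in a chart, where $\alpha_v=dd^cU$ with $U$ plurisubharmonic.

(a) The standard regularizations $U_\delta$ decrease to $U$, so $(dd^cU_\delta)^q\wedge S\to\alpha_v^q\wedge S$ weakly. Also $dd^cU_\delta\to a$ almost everywhere. Fatou's lemma gives the claim.

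(b) By (F4), for each constant $\beta>0$ we have, almost everywhere,
\[
\frac{a\wedge\beta^{n-1}}{\beta^n}\left(\frac{\beta^n}{\sigma^n}\right)^{1/n}\ge f^{1/n}.
\]
The infimum of the left side over a countable dense set of forms $\beta$ is $(a^n/\sigma^n)^{1/n}$.

(c) Almost every point $x$ of $\{v=0\}$ is a density point of this set and a Lebesgue point of $a$, at which the singular part of $\alpha_v$ has density zero. Fix such a point and put $v_r(z)=r^{-2}v(x+rz)$. On the unit ball, $v_r\le0$, $v_r(0)=0$ and $dd^cv_r$ is bounded below uniformly in $r$. By (F5), the family is relatively compact in $L^1_{loc}$. Since $v_r\to0$ in measure as $r\to0$, we get $dd^cv_r\to0$ weakly. On the other hand, $dd^cv_r\to a(x)-\sigma(x)$.
\end{proof}

\bigskip

\textbf{Averaging over the scale.} The group $\chi(\Gamma)$ may be dense in $\R$, and then the sets $\{|\rho|\le c\}$ are not compact. We deal with this by working with all the forms $\omega_t$ at once.

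A family $(F_t)_{t\in\R}$ of functions, forms or currents on $\tM$ is \emph{equivariant} if it depends measurably on $t$ and $\gamma^*F_t=F_{t+\chi(\gamma)}$ for all $\gamma\in\Gamma$. The families $\rho_t$ and $\omega_t$ are equivariant. For an equivariant family of measures $\mu_t$, the integral $\int_\R\mu_t\,dt$ is $\Gamma$-invariant and descends to $M$. We denote its total mass by $\av{\mu_t}$. Explicitly, fix a smooth function $\varphi\ge0$ on $\tM$, with compact support $K$, such that $\sum_\gamma\gamma^*\varphi=1$. Then
\[
\av{\mu_t}=\int_\R dt\int_{\tM}\varphi\,\mu_t .
\]
For a function $b$ on $\R$ and a form $\nu$ of top degree on $M$, this gives
\begin{equation}
\label{eq:fubini}
\av{b(\rho_t)\,\nu}=\int_\R b(s)\,ds\cdot\int_M\nu .
\end{equation}

We shall integrate by parts in the following situation. The functions $v_t$ are equivariant and uniformly bounded, vanish on $\{\rho_t\ge R\}$, and are locally differences of bounded plurisubharmonic functions. The currents $T_t$ are equivariant, closed and positive. On compact sets, the masses of $T_t$ and $dd^c(v_tT_t)$ are locally bounded in $t$. Finally, $\Psi_t=\zeta(\rho_t)\Psi$, where $\Psi$ is a smooth form on $M$ and $\zeta$ is a smooth function vanishing near $-\infty$. Then, in the appropriate degrees,
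\begin{equation}
\label{eq:parts}
\av{\Psi_t\wedge dd^cv_t\wedge T_t}=\av{v_t\,T_t\wedge dd^c\Psi_t},\qquad\av{d(v_t\Psi_t)}=0 .
\end{equation}
Indeed, only a bounded interval of values of $t$ contributes near $K$. Integrate by parts on $\tM$ for each $t$, and then integrate in $t$. Every term containing a derivative of $\varphi$ becomes the pairing of $d\varphi$, $d^c\varphi$ or $dd^c\varphi$ with a $\Gamma$-invariant current. Such a pairing vanishes, because $\sum_\gamma\gamma^*\varphi$ is constant.

\section{The main result}
\label{sec:main}

Fix $L\ge1$ and $\eps>0$. Define a continuous function $g$ on $\R$ by
\[
g(s)=\begin{cases}e^{n(s+L)},&s\le-L,\\ 1,&-L\le s\le0,\\ \max(1-s,0),&s\ge0.\end{cases}
\]
The function $e^{-ns}g(s)$ is non-increasing and at most $e^{nL}$, and $\int_\R g\le2L$. We begin by solving the obstacle problem.

\begin{lemma}
\label{lem:env}
There are constants $A,R>0$, depending on $L$ and $\eps$, and an equivariant family of $\omega_t$-psh functions $u_t$ on $\tM$ with the following properties, where $\alpha_t=\omega_t+dd^cu_t$:
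\begin{enumerate}[(i)]
\item $-A\le u_t\le0$, and $u_t=0$ on $\{\rho_t\ge R\}$;
\item $e^{-t}u_t$ is non-decreasing in $t$;
\item $e^{\eps u_t}g(\rho_t)\,\omega^n\le\alpha_t^n\le g(\rho_t)\,\omega^n+\one_{\{u_t=0\}}\,\omega_t^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S_t$ be the set of bounded $\omega_t$-psh functions $v\le0$ on $\tM$ such that
\[
(\omega_t+dd^cv)^n\ge e^{\eps v}g(\rho_t)\,\omega^n .
\]
We first exhibit an element of $\mathcal S_t$. Put $A=nL/\eps$ and choose a smooth function $b:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Let $v_0=-A\,b(\rho_t-R)$. The form $dd^cv_0$ is supported in $\{R-1\le\rho_t\le R\}$ and is bounded below by $-CA\omega$, with $C$ independent of $t$ and $R$. So $v_0$ is $\omega_t$-psh once $R\ge2$ and $e^{R-1}\ge CA$. On $\{\rho_t<R-1\}$ we have $v_0=-A$ and $\omega_t^n=e^{n\rho_t}\omega^n\ge e^{-\eps A}g(\rho_t)\omega^n$. Elsewhere $g(\rho_t)=0$. Hence $v_0\in\mathcal S_t$.

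Let $u_t$ be the upper semicontinuous regularization of $\sup\mathcal S_t$. By (F2), $\mathcal S_t$ is stable under taking maxima. Choquet's lemma and (F1) then give $u_t\in\mathcal S_t$. This proves (i) and the first inequality in (iii).

Pullback by $\gamma$ maps $\mathcal S_t$ onto $\mathcal S_{t+\chi(\gamma)}$, so $\gamma^*u_t=u_{t+\chi(\gamma)}$. If $v\in\mathcal S_t$ and $\delta>0$, then $e^\delta v\in\mathcal S_{t+\delta}$, because $e^\delta v\le v$ and $g(s+\delta)\le e^{n\delta}g(s)$. This proves (ii).

Property (ii) also settles measurability. In a chart, the convolutions of $e^{-t}u_t$ with a smooth non-negative kernel are monotone in $t$ and smooth in $x$. They and their derivatives in $x$ are therefore Borel functions of $(t,x)$. The function $u_t$, the currents $\alpha_t^j$ and the absolutely continuous part of $\alpha_t$ are all limits of expressions in these convolutions.

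It remains to prove the second inequality in (iii). On $\{u_t=0\}$ it follows from (F2) applied to $\max(u_t,0)=0$. The set $\{u_t<0\}$ is open. Each of its points lies in a coordinate ball $B$ on whose closure $u_t\le-\delta<0$ and $\omega_t$ has a potential of oscillation less than $\delta$. Take continuous functions on $\del B$ decreasing to $u_t$, and let $v_j$ be the corresponding solutions given by (F3), with $\mu=g(\rho_t)\omega^n$. They decrease to a function $v\ge u_t$ which solves the same equation in $B$ and satisfies $\limsup v\le u_t$ on $\del B$. The maximum principle gives $v\le0$.

The function equal to $v$ in $B$ and to $u_t$ outside $B$ is thus $\omega_t$-psh and non-positive. It belongs to $\mathcal S_t$, since $\del B$ has Lebesgue measure zero. Hence $v=u_t$ in $B$, and $\alpha_t^n=e^{\eps u_t}g(\rho_t)\omega^n\le g(\rho_t)\omega^n$ there.
\end{proof}

The next lemma controls what happens at the end $\rho\to-\infty$. It is the only place where the differential conditions of Definition \ref{def:adm} are used.

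\begin{lemma}
\label{lem:flux}
Let $S$ be an admissible $(n-q,n-q)$-form. Then the following integrals converge absolutely, and
\[
\av{\alpha_t^n-\omega_t^n}=0,\qquad\av{(\alpha_t^q-\omega_t^q)\wedge S}\le0 .
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $L$, $\eps$ and $S$. For $N\ge1$ choose a smooth non-decreasing function $\zeta_N$, equal to $0$ on $(-\infty,-2N]$ and to $1$ on $[-N,\infty)$, with $\zeta_N'\le C/N$ and $|\zeta_N''|\le C/N^2$. We write $\zeta,\zeta',\zeta''$ for these functions evaluated at $\rho_t$. For a smooth form $\Psi$ on $M$,
\begin{equation}
\label{eq:cutoff}
dd^c(\zeta\Psi)=\zeta\,dd^c\Psi+O(1/N),
\end{equation}
and the error term is supported in $\{-2N\le\rho_t\le-N\}$.

\smallskip

\emph{Step 1: the masses are finite.} Put $m_j=\av{\one_{\{\rho_t\le R\}}\,\alpha_t^j\wedge\omega^{n-j}}$ for $1\le j\le n$. By \eqref{eq:parts}, \eqref{eq:cutoff}, \eqref{eq:gaud} and \eqref{eq:fubini},
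\[
\av{\zeta\,dd^cu_t\wedge\omega^{n-1}}=\av{u_t\,dd^c(\zeta\omega^{n-1})}\le C
\]
independently of $N$. Also $\av{\one_{\{\rho_t\le R\}}\,\omega_t\wedge\omega^{n-1}}<\infty$, by \eqref{eq:fubini}. Letting $N\to\infty$ gives $m_1<\infty$. For $1\le j<n$ we have in the same way
\[
\av{\zeta\,dd^cu_t\wedge\alpha_t^j\wedge\omega^{n-j-1}}=\av{u_t\,\alpha_t^j\wedge dd^c(\zeta\omega^{n-j-1})}\le Cm_j .
\]
Since $\omega_t\le e^R\omega$ on $\{\rho_t\le R\}$, we get $m_{j+1}\le Cm_j$. So all $m_j$ are finite. The measures in the statement vanish on $\{\rho_t>R\}$, so the integrals converge absolutely.

\smallskip

\emph{Step 2: the case $q\ge2$.} We include here the case $q=n$, $S=1$. Write
\[
\alpha_t^q-\omega_t^q=dd^cu_t\wedge T_t,\qquad T_t=\sum_{j=0}^{q-1}\alpha_t^j\wedge\omega_t^{q-1-j}.
\]
The current $T_t$ is closed and strongly positive. As $q\ge2$, Step 1 and \eqref{eq:fubini} show that $\av{\one_{\{\rho_t\le R\}}\,T_t\wedge\omega^{n-q+1}}<\infty$. By \eqref{eq:parts} and \eqref{eq:cutoff},
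\[
\av{\zeta\,(\alpha_t^q-\omega_t^q)\wedge S}=\av{\zeta\,u_t\,T_t\wedge dd^cS}+O(1/N).
\]
The first term on the right is non-positive, because $u_t\le0$ and $dd^cS$ is positive. It is zero if $S=1$. Letting $N\to\infty$ proves the claim.

\smallskip

\emph{Step 3: the case $q=1$.} We first bound the energy of $u_t$. The function $v_t=u_t^2+2Au_t$ is bounded and vanishes on $\{\rho_t\ge R\}$. It satisfies
\[
dd^cv_t=2(u_t+A)\,dd^cu_t+2\,du_t\wedge d^cu_t\ge-2A\,\one_{\{\rho_t\le R\}}\,\omega_t+2\,du_t\wedge d^cu_t .
\]
As in Step 1, $\av{\zeta\,dd^cv_t\wedge\omega^{n-1}}\le C$ independently of $N$. Hence
\begin{equation}
\label{eq:energy}
\av{du_t\wedge d^cu_t\wedge\omega^{n-1}}<\infty .
\end{equation}

Since $dd^cS=0$, we have
\[
dd^c(\zeta S)=\zeta''\,d\rho\wedge d^c\rho\wedge S+\zeta'\,W,\qquad W=dd^c\rho\wedge S+d\rho\wedge d^cS-d^c\rho\wedge dS .
\]
The form $W$ is defined on $M$. Stokes' theorem, applied to $d^c(d\rho\wedge S)$ and to $d(d^c\rho\wedge S)$, gives
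\[
\int_Md\rho\wedge d^cS=-\deg S,\qquad\int_Md^c\rho\wedge dS=\deg S .
\]
So $\int_MW=-\deg S\ge0$, and we can write $W=c\,\omega^n+d\Psi$ with a constant $c\ge0$ and a smooth form $\Psi$ on $M$. Using both formulas in \eqref{eq:parts},
\[
\av{\zeta\,dd^cu_t\wedge S}=c\av{\zeta'u_t\,\omega^n}+\av{\zeta''u_t\,(d\rho\wedge d^c\rho\wedge S-d\rho\wedge\Psi)}-\av{\zeta'\,du_t\wedge\Psi}.
\]
The first term on the right is non-positive. The second is $O(1/N)$ by \eqref{eq:fubini}. The third is $O(N^{-1/2})$ by \eqref{eq:energy} and the Cauchy--Schwarz inequality. Letting $N\to\infty$ finishes the proof.
\end{proof}

We now combine the two lemmas.

\begin{proposition}
\label{prop:ae}
Let $S_1,\dots,S_r$ be admissible forms, with $S_i$ of bidegree $(n-q_i,n-q_i)$. For $x\in M$ put
\[
\kappa(x)=\inf_\beta\ \sum_{i=1}^r\frac{\beta^{q_i}\wedge S_i}{\omega^n},
\]
where $\beta$ runs over the positive definite $(1,1)$-forms at $x$ with $\beta^n=\omega^n$. Then $\kappa=0$ almost everywhere.
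\end{proposition}

\begin{proof}
The function $\kappa$ is non-negative, bounded and upper semicontinuous. Let $u_t$ be given by Lemma \ref{lem:env}, let $a_t$ be the absolutely continuous part of $\alpha_t$, and set
\[
D_t=\{u_t<0\},\qquad E_t=\{-L\le\rho_t\le0\}.
\]
Here $C$ denotes constants independent of $L$ and $\eps$, and $C_L$ denotes constants independent of $\eps$.

\smallskip

\emph{Step 1: the volume of $D_t$.} By Lemma \ref{lem:env}(iii), $\alpha_t^n-\omega_t^n\le g(\rho_t)\omega^n-\one_{D_t}\omega_t^n$. Lemma \ref{lem:flux} and \eqref{eq:fubini} give
\begin{equation}
\label{eq:vol}
\av{\one_{D_t}\,e^{n\rho_t}\omega^n}=\av{\one_{D_t}\,\omega_t^n}\le\av{g(\rho_t)\,\omega^n}\le CL .
\end{equation}

\smallskip

\emph{Step 2: the mass of an admissible form.} Let $S=S_i$ and $q=q_i$, so that $1\le q\le n-1$. By Lemma \ref{lem:ac}(a) and (c),
\[
(\alpha_t^q-\omega_t^q)\wedge S\ge\one_{D_t}\,(a_t^q-\omega_t^q)\wedge S .
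\]
Since $S$ is bounded, Lemma \ref{lem:flux} yields
\begin{equation}
\label{eq:bounded}
\av{\one_{D_t}\,a_t^q\wedge S}\le\av{\one_{D_t}\,\omega_t^q\wedge S}\le C\av{\one_{D_t}\,e^{q\rho_t}\omega^n}.
\end{equation}
For every real $s$,
\[
e^{qs}\le e^{qs}\,\one_{\{ns\le\log L\}}+L^{q/n-1}e^{ns}.
\]
By \eqref{eq:fubini} and \eqref{eq:vol}, the right side of \eqref{eq:bounded} is therefore at most $CL^{q/n}$. On $E_t\setminus D_t$ we have $a_t=\omega_t$ almost everywhere, and $\av{\one_{E_t}\omega_t^q\wedge S}\le C$. Altogether,
\begin{equation}
\label{eq:mass}
\av{\one_{E_t}\,a_t^{q_i}\wedge S_i}\le CL^{q_i/n},\qquad i=1,\dots,r .
\end{equation}

\smallskip

\emph{Step 3: a bound for $u_t$ independent of $\eps$.} Suppose that $u_t<0$ on all of $K$ for some $t$. By Lemma \ref{lem:env}(ii), $K\subset D_{t'}$ for every $t'\le t$. Then \eqref{eq:vol} gives
\[
\frac{e^{nt}}{n}\int_{\tM}\varphi\,\tilde\omega^n\le CL .
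\]
So there is a number $t_0$, depending on $L$ but not on $\eps$, such that $u_t$ vanishes somewhere on $K$ whenever $t\ge t_0$.

The values of $t$ for which $E_t$ meets $K$ lie in a bounded interval $J$, which depends only on $L$. Because the metric is strict, there is $\gamma\in\Gamma$ with $J+\chi(\gamma)\subset[t_0,\infty)$. For $t\in J$ the function $\gamma^*u_t=u_{t+\chi(\gamma)}$ vanishes somewhere on $K$, so $u_t$ vanishes somewhere on $\gamma(K)$. All these functions $u_t$ are non-positive and $e^{\sup J}\tilde\omega$-psh on the connected manifold $\tM$. By (F5) they are bounded in $L^1(K)$ by a constant $C_L$. Hence
\begin{equation}
\label{eq:L1}
\av{\one_{E_t}\,|u_t|\,\omega^n}\le C_L .
\end{equation}

\smallskip

\emph{Step 4: conclusion.} Let $F_t=E_t\cap\{e^{\eps u_t}<1/2\}$. By \eqref{eq:L1}, $\av{\one_{F_t}\omega^n}\le\eps C_L$. By Lemma \ref{lem:env}(iii) and Lemma \ref{lem:ac}(b), $a_t^n\ge\frac12\omega^n$ almost everywhere on $E_t\setminus F_t$. At such a point we can take $\beta=(\omega^n/a_t^n)^{1/n}a_t$ in the definition of $\kappa$, which gives
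\[
\kappa\,\omega^n\le2\sum_ia_t^{q_i}\wedge S_i .
\]
By \eqref{eq:fubini} and \eqref{eq:mass},
\[
L\int_M\kappa\,\omega^n=\av{\one_{E_t}\,\kappa\,\omega^n}\le C\sum_iL^{q_i/n}+\eps C_L .
\]
Let $\eps\to0$, divide by $L$, and let $L\to\infty$. Since all $q_i<n$, we obtain $\int_M\kappa\,\omega^n=0$.
\end{proof}

\bigskip

The main theorem now follows by linear algebra.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose admissible forms $S_1,\dots,S_r$ whose values at $x$ span, in each degree, the same real vector space as the values of all admissible forms. The condition $S(e_I)=0$ is linear in $S$, so it is enough to treat $S_1,\dots,S_r$.

By Proposition \ref{prop:ae}, there are points $x_k\to x$ and positive definite forms $\beta_k$ at $x_k$ such that $\beta_k^n=\omega^n$ and $\beta_k^{q_i}\wedge S_i/\omega^n\to0$ for each $i$. Diagonalize $\beta_k$ in an $\omega$-orthonormal basis $e^{(k)}$, with eigenvalues $\exp\lambda_j^{(k)}$, so that $\sum_j\lambda_j^{(k)}=0$. After passing to a subsequence, $e^{(k)}$ converges to an orthonormal basis $e$ at $x$.

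Suppose that $S_i(e_I)>0$. Then $S_i(e^{(k)}_I)$ stays bounded away from zero for large $k$. All terms in \eqref{eq:trace} are non-negative, so $\lambda_I^{(k)}\to+\infty$. There are only finitely many pairs $(i,I)$. Hence, for $k$ large, the weights $\lambda=\lambda^{(k)}$ satisfy $\lambda_I>0$ whenever $S_i(e_I)>0$ for some $i$. The basis $e$ and these weights have the required property.
\end{proof}

\bigskip

We turn to the consequences. In all of them $M$ is a compact strict lcK manifold of dimension $n$.

\begin{corollary}
\label{cor:wedge}
If $S_1,\dots,S_r$ are admissible, $S_i$ has bidegree $(p_i,p_i)$ and $p_1+\dots+p_r=n$, then $S_1\wedge\dots\wedge S_r=0$.
\end{corollary}

\begin{proof}
Fix $x$, take $e$ and $\lambda$ as in the proof of the theorem, and put $\beta_s=\sum_je^{s\lambda_j}\,ie_j^*\wedge\bar e_j^*$. By \eqref{eq:trace} and \eqref{eq:norm}, $|S_i|_{\beta_s}\to0$ as $s\to+\infty$. So the $\beta_s$-norm of the product tends to zero. This norm does not depend on $s$, because the product has top degree and $\beta_s^n=\omega^n$.
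\end{proof}

\begin{corollary}
\label{cor:hol}
If $\tau$ and $\tau'$ are holomorphic forms on $M$ of degrees $p$ and $n-p$, with $0<p<n$, then $\tau\wedge\tau'=0$. In particular, if $n=2m\ge4$, every holomorphic $2$-form $\tau$ satisfies $\tau^m=0$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:wedge} to the forms of Example \ref{ex:adm}(c).
\end{proof}

\begin{corollary}
\label{cor:prod}
\leavevmode
\begin{enumerate}[(a)]
\item Let $X,Y$ be compact complex manifolds of dimensions $m,m'<n$, with $m+m'\le n+1$. Then no holomorphic map $M\to X\times Y$ has rank $n$ at any point.
\item $M$ is not the quotient of a product $\hat X\times\hat Y$ of complex manifolds of positive dimension by a group of deck transformations which acts diagonally and preserves a smooth volume form on each factor.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $h,h'$ be the pullbacks to $M$ of Gauduchon metrics on $X$ and $Y$. At a point where the map has rank $n$ we have $(h+h')^n>0$, and necessarily $m+m'\ge n$. If $m+m'=n$, then $(h+h')^n$ is a multiple of $h^m\wedge h'^{m'}$. If $m+m'=n+1$, then $m,m'\ge2$ and $(h+h')^n$ is a linear combination of $h^m\wedge h'^{m'-1}$ and $h^{m-1}\wedge h'^{m'}$. All the powers of $h$ and $h'$ which occur are admissible, by Example \ref{ex:adm}(a) and (b). So $(h+h')^n=0$ by Corollary \ref{cor:wedge}, a contradiction.

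(b) The two volume forms would descend to closed positive forms on $M$ with non-zero product.
\end{proof}

Applied to the identity of $X\times Y$, part (a) is the theorem of \cite{sta26}. Applied to an inclusion, it shows that no smooth hypersurface of $X\times Y$ is strict lcK when $\dim X,\dim Y\ge2$. The restriction on the dimensions is needed, since $X\times\{y\}$ is a hypersurface when $Y$ is a curve.

\smallskip

We say that a compact complex submanifold $V\subset M$ \emph{moves freely} if it is a member of a smooth proper family $(V_s)_{s\in\Delta}$ of submanifolds, parametrized by a polydisc, whose evaluation map to $M$ is a submersion. For example, a general fibre of a surjective holomorphic map with connected fibres moves freely.

\begin{corollary}
\label{cor:free}
If $V,W\subset M$ move freely and have positive complementary dimensions, then $[V]\cdot[W]=0$.
\end{corollary}

\begin{proof}
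Let $\mu$ be a smooth probability measure with compact support in $\Delta$. The current $S_V=\int_\Delta[V_s]\,d\mu(s)$ is closed, positive and cohomologous to $[V]$. It is the direct image of a smooth compactly supported form under a submersion, so it is smooth. Define $S_W$ in the same way. Then $[V]\cdot[W]=\int_MS_V\wedge S_W=0$ by Corollary \ref{cor:wedge}.
\end{proof}

\begin{corollary}
\label{cor:metrics}
At every point of $M$, each admissible $(p,p)$-form vanishes on some complex $p$-plane. In particular, for any Hermitian metric $h$ on $M$:
\begin{enumerate}[(a)]
\item if $dd^ch^{n-1}=0$, then $\deg h^{n-1}>0$, so $h$ is neither K\"ahler nor balanced;
\item if $1\le p\le n-2$, then $dd^ch^p$ is not a positive form. In particular it is non-zero, so for $n\ge3$ the metric $h$ is neither pluriclosed nor astheno-K\"ahler.
\end{enumerate}
\end{corollary}

\begin{proof}
In Theorem \ref{thm:main}, let $I$ be the set of indices of the $p$ smallest weights. Then $\lambda_I\le0$. On the other hand, $h^p$ vanishes on no $p$-plane, so it is not admissible.
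\end{proof}

Part (a) recovers the results of \cite{vai80}, \cite{psy26} and \cite{go26} on these metrics.

\bigskip

We close with a limitation of the method. The estimate \eqref{eq:bounded} uses that $S$ is bounded. Meromorphic maps, and families of subvarieties with base points, give closed positive currents which are smooth only outside an analytic set, and our proof does not apply to them.

\begin{question}
Does Theorem \ref{thm:main} hold almost everywhere for the absolutely continuous parts of finitely many arbitrary closed positive currents?
\end{question}

A positive answer would extend Corollary \ref{cor:free} to all covering families of subvarieties.

\begin{thebibliography}{OVV24}

\bibitem[BT79]{bt79} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for an equation of complex Monge--Amp\`ere type}, in: Partial differential equations and geometry (Park City, 1977), Lecture Notes in Pure and Appl. Math. 48, Dekker, 1979, 39--50.

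\bibitem[BT82]{bt82} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem[Ceg84]{ceg84} U. Cegrell, \emph{On the Dirichlet problem for the complex Monge--Amp\`ere operator}, Math. Z. 185 (1984), 247--251.

\bibitem[Chi16]{chi16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), 603--615.

\bibitem[Dem]{dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DP04]{dp04} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247--1274.

\bibitem[DT21]{dt21} E. Di Nezza, S. Trapani, \emph{Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021), 1337--1352.

\bibitem[Din09]{din09} S. Dinew, \emph{An inequality for mixed Monge--Amp\`ere measures}, Math. Z. 262 (2009), 1--15.

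\bibitem[Gau77]{gau77} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977), 387--390.

\bibitem[GO26]{go26} G. Gentili, A. Otiman, \emph{On the existence of special Hermitian metrics on lcK manifolds}, arXiv:2612.03955.

\bibitem[GZ17]{gz17} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[Ist19]{is19} N. Istrati, \emph{Existence criteria for special locally conformally K\"ahler metrics}, Ann. Mat. Pura Appl. 198 (2019), 335--353.

\bibitem[OPV14]{opv14} L. Ornea, M. Parton, V. Vuletescu, \emph{Holomorphic submersions of locally conformally K\"ahler manifolds}, Ann. Mat. Pura Appl. 193 (2014), 1345--1351.

\bibitem[OV24a]{ovbook} L. Ornea, M. Verbitsky, \emph{Principles of locally conformally K\"ahler geometry}, Progress in Mathematics 354, Birkh\"auser, 2024.

\bibitem[OV24b]{ov24} L. Ornea, M. Verbitsky, \emph{Balanced metrics and Gauduchon cone of locally conformally K\"ahler manifolds}, arXiv:2407.04623.

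\bibitem[OVV24]{ovv24} L. Ornea, M. Verbitsky, V. Vuletescu, \emph{Do products of compact complex manifolds admit LCK metrics?}, Bull. Lond. Math. Soc. 56 (2024), 756--766.

\bibitem[PSY26]{psy26} C. Pan, L. Sheng, H. You, \emph{Weight-degree positivity for strict locally conformally K\"ahler manifolds}, arXiv:2612.01497.

\bibitem[RW15]{rwn15} J. Ross, D. Witt Nystr\"om, \emph{The Hele-Shaw flow and moduli of holomorphic discs}, Compos. Math. 151 (2015), 2301--2328.

\bibitem[Sta26]{sta26} M. Stanciu, \emph{On products of locally conformally K\"ahler manifolds}, arXiv:2609.05964.

\bibitem[Tsu99]{ts99} K. Tsukada, \emph{The canonical foliation of a compact generalized Hopf manifold}, Differential Geom. Appl. 11 (1999), 13--28.

\bibitem[Vai80]{vai80} I. Vaisman, \emph{On locally and globally conformal K\"ahler manifolds}, Trans. Amer. Math. Soc. 262 (1980), 533--542.

\end{thebibliography}

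\end{document}
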